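\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}

\title[Singular continuous spectrum at criticality]{Singular continuous spectrum for critical power-law random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumptions}{Assumptions}
\numberwithin{equation}{section}

\newcommand{\EE}{{\mathbb E}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Av}{{\mathbb A}}
\newcommand{\Bb}{{\mathcal B}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Jj}{{\mathcal J}}
\newcommand{\Nn}{{\mathcal N}}
\DeclareMathOperator{\tr}{tr}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}

\begin{document}

\begin{abstract}
We study the real symmetric random matrix on $\ell^2(\ZZ)$ whose entries are independent Gaussians of size $|x-y|^{-1}$, the standard model of a system at the Anderson transition. We prove that its spectrum is almost surely purely singular continuous, at all energies and for every band width. On each bounded interval the spectral measures are carried by a set of Hausdorff dimension less than one and vanish on sets of small packing dimension. The proof combines a Jensen inequality in the hyperbolic plane, iterated in the spectral parameter, with a bound on the displacement of waves (the key estimate) that comes from a sum rule for the transmission out of an interval. The result survives the addition of any bounded ergodic Schr\"odinger operator. Thus arbitrarily weak hopping of this kind turns one-dimensional Anderson localization into singular continuous spectrum.
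\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper is about random operators
\begin{equation}\label{model}
H=-\lambda\Delta+Q+W\qquad\text{on }\ell^2(\ZZ).
\end{equation}
Here $\Delta$ is the adjacency operator, $Q$ is a bounded ergodic potential, and $W$ is a real symmetric matrix with independent Gaussian entries of size $|x-y|^{-1}$. The case $\lambda=0$, $Q=0$ is the critical power-law random band matrix of Mirlin, Fyodorov, Dittes, Quezada and Seligman \cite{MFDQS}.

Both sides of the Anderson transition are now accessible in several models. On the Bethe lattice one has localization \cite{AM}, absolutely continuous spectrum \cite{K,AW} and, for large degree, a mobility edge \cite{AL}. Froese, Lee, Sadel, Spitzer and Stolz \cite{FLSSS} found a correlated potential on the binary tree for which an increasing coupling constant leads from pure point spectrum to absolutely continuous spectrum and back. The recent preprints \cite{O1,O2} treat weak disorder on $\ZZ^d$ for $d\ge3$ and $d=2$.

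These results do not say what happens at the transition itself. There the states are expected to be neither localized nor extended, but fractal \cite{EM}. An isolated mobility edge carries no spectral weight, so this behavior cannot show in the spectral type. It can in models that are critical on a whole interval of energies. Anderson \cite{A} noticed that hopping of size $|x-y|^{-d}$ is marginal in dimension $d$, and Levitov \cite{L} argued that it destroys localization. For random entries of size $|x-y|^{-p}$ on $\ZZ$, the prediction of \cite{MFDQS} is localization for $p>1$, extended states for $p<1$, and criticality for $p=1$ at all energies and all band widths. This has made $p=1$ the main testing ground of the physical theory \cite{EM}.

The rigorous results known to us stay away from this point. Localization for power-law hopping is proved in \cite{AM} at large disorder and in \cite{JS} at all disorder strengths. For a hierarchical analogue of $W$, von Soosten and Warzel \cite{SW1,SW2} treat regimes on both sides of the critical exponent. Singular continuous spectrum is known for random operators that are not translation invariant, such as those with critically decaying potentials \cite{KLS}. We know of no translation invariant random matrix with independent entries for which it has been established.

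We prove criticality for $p=1$ under the following hypotheses.

\begin{assumptions}\label{ass}
The entries $W(x,y)=W(y,x)$, $x\le y$, are independent centered real Gaussians with variance $J(x-y)$. The function $J$ is even and, for some $\kappa<\infty$,
\begin{equation}\label{J}
\kappa^{-1}(1+|r|)^{-2}\le J(r)\le\kappa\,(1+|r|)^{-2},\qquad r\in\ZZ .
\end{equation}
The number $\lambda$ is real. The potential $Q$ is a real stationary ergodic process, bounded by a constant and independent of $W$.
\end{assumptions}

This includes $J(r)=(1+r^2/b^2)^{-1}$ for every band width $b>0$. Almost surely $H$ is essentially self-adjoint on the finitely supported vectors (Lemma~\ref{basic}), and we write $H$ for its closure as well. Let $\mu_x$ be the spectral measure of $\delta_x$. Its lower and upper local dimensions are
\[
d_x^-(E)=\liminf_{r\downarrow0}\frac{\log\mu_x([E-r,E+r])}{\log r},\qquad
d_x^+(E)=\limsup_{r\downarrow0}\frac{\log\mu_x([E-r,E+r])}{\log r}.
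\]

\begin{theorem}\label{scthm}
Under Assumptions~\ref{ass}, almost surely the spectrum of $H$ is $\RR$ and is purely singular continuous. Moreover, for every bounded interval $I$ there is a nonrandom $\alpha>0$ such that, almost surely, for all $x\in\ZZ$ and $\mu_x$-almost all $E\in I$,
\begin{equation}\label{dims}
d_x^-(E)\le 1-\alpha/2\qquad\text{and}\qquad d_x^+(E)\ge\alpha .
\end{equation}
\end{theorem}

By \cite[Chapter~10]{F}, \eqref{dims} implies that in $I$ the spectral measures are carried by a set of Hausdorff dimension at most $1-\alpha/2$, and that they vanish on Borel subsets of $I$ of packing dimension less than $\alpha$.

Theorem~\ref{scthm} will be derived from a statement about the local density of states $\rho(z)=\Im\langle\delta_0,(H-z)^{-1}\delta_0\rangle$. At a typical energy, $\rho(E+i\eta)$ is of order $1$ in an absolutely continuous phase and of order $\eta$ in a localized phase. Put
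\[
\beta_-(E)=\liminf_{\eta\downarrow0}\frac{\log\rho(E+i\eta)}{\log\eta},\qquad
\beta_+(E)=\limsup_{\eta\downarrow0}\frac{\log\rho(E+i\eta)}{\log\eta}.
\]
Our main technical result excludes both behaviors by a power of $\eta$.

\begin{theorem}\label{mainthm}
Under Assumptions~\ref{ass}, for every bounded interval $I$ there is an $\alpha>0$ such that for Lebesgue-almost every $E\in I$, almost surely,
\[
\beta_+(E)\ge\alpha\qquad\text{and}\qquad\beta_-(E)\le1-\alpha .
\]
\end{theorem}

It is shown in \cite{FLSSS} that the localization produced by a one-dimensional random potential withstands certain small perturbations, and it is asked there which other perturbations it withstands. On the line, $W$ is one that it does not withstand at any coupling.

\begin{coro}\label{cor}
Let $Q$ be i.i.d.\ with a bounded, compactly supported density, and let $W$ be as in Assumptions~\ref{ass}. Then $-\Delta+Q+gW$ almost surely has pure point spectrum for $g=0$, and purely singular continuous spectrum for each $g\ne0$.
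\end{coro}

The paper is arranged as follows. Section~\ref{secproof} deduces Theorem~\ref{scthm} from Theorem~\ref{mainthm}. Section~\ref{secred} reduces Theorem~\ref{mainthm} to bounds on a hyperbolic derivative. These bounds are proved in Section~\ref{secest}, up to a key estimate which occupies Section~\ref{seckey}. Section~\ref{secmain} completes the proofs of Theorem~\ref{mainthm} and Corollary~\ref{cor}. Three technical lemmas are proved in Section~\ref{sectech}.

Our starting point is an idea of \cite{FLSSS}: a logarithmic moment, made strictly negative by Jensen's inequality in the hyperbolic plane, gives decay at any disorder. There the iteration runs in space and rests on a recursion in one variable. No such recursion exists for \eqref{model}, so we iterate in the spectral parameter. Each halving of $\eta$ changes $\log\rho$ by an amount governed by the hyperbolic derivative $\theta\in[0,1]$ of the Green function. We show that $\theta$ stays away from both $0$ and $1$ on average. Scale invariance is the reason: on every interval of $R$ sites, $W$ contains an independent GOE matrix whose entries are as large as the level spacing $1/R$. To keep $\theta$ away from $0$ we must also know that a wave travels a distance $O(t)$ in time $t$. This is the key estimate.

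Several other ingredients have earlier sources. Hyperbolic derivatives were used to study singular measures in \cite{AAN}, and $\theta$ is known in physics as phase rigidity \cite{LBB}. The passage from Borel transforms to dimensions through rank one perturbations follows \cite{SiW,RJLS}. That a Cauchy average acts as absorption goes back to Lloyd \cite{Ll}. It is used in \cite{O2} to compare scattering matrices of open systems, and Lemma~\ref{cauchy} is a comparison of this kind. Lemma~\ref{moments} uses the resampling argument of \cite{CGK}.

Some questions are left open.
\begin{enumerate}[(i)]
\item One expects $\beta_-=\beta_+$ and $d_x^-=d_x^+$. We do not prove this. In particular, we do not show that the Hausdorff dimension is positive.
\item Our $\alpha$ is not sharp, and we obtain no formula for the multifractal exponents described in \cite{EM}.
\item The proof uses that the entries of $W$ are real and Gaussian and that the lattice is one-dimensional. Singular continuous spectrum should persist for other distributions, and for weak hopping of size $|x-y|^{-d}$ on $\ZZ^d$.
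\end{enumerate}

\section{Proof of Theorem~\ref{scthm}}\label{secproof}

We first fix notation. Throughout, $z=E+i\eta$ with $0<\eta\le1$, $t=1/\eta$ and $\eta_j=2^{-j}$. We write $\chi_B$ for multiplication by the indicator of $B\subset\ZZ$ and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Inner products are linear in the second argument. Constants $C$ and $c$ are positive and depend only on $\kappa$, $\lambda$, the bound on $Q$ and, where one is present, the energy interval.

The resolvent $G=(H-z)^{-1}$ is a symmetric matrix, so $G^*=\bar G$. Put
\[
P=\Im G=\eta GG^*,\qquad\psi_x=G\delta_x,\qquad\rho_x=P(x,x)=\eta\|\psi_x\|^2,
\]
so that $\rho=\rho_0$. Let $h=(H(x,0))_{x\ne0}$, and let $G^\circ$ be the resolvent of $H$ restricted to $\ZZ\setminus\{0\}$. The Schur complement formula gives
\begin{equation}\label{schur}
G(0,0)=\frac1{H(0,0)-\Sigma},\qquad\psi_0=G(0,0)(\delta_0-G^\circ h),\qquad\Sigma=z+\langle h,G^\circ h\rangle .
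\end{equation}
Here $\gamma:=\Im\Sigma>0$, and $\Sigma$ does not depend on $W(0,0)$. Let $\EE_0$ be the average over $W(0,0)$. By \eqref{schur},
\begin{equation}\label{specav}
\EE_0\,\rho(z)\le C,\qquad\text{hence}\qquad\EE_0\,\mu_0(\Nn)\le C|\Nn|
\end{equation}
for every Borel set $\Nn\subset\RR$.

\begin{lemma}\label{basic}
Under Assumptions~\ref{ass} the following hold.
\begin{enumerate}[{\rm(i)}]
\item Almost surely $H$ is essentially self-adjoint on the finitely supported vectors.
\item For Lebesgue-almost every $E$, $\beta_-(E)$ and $\beta_+(E)$ are almost surely constant.
\item The density of $\EE\mu_0$ is bounded below on bounded intervals. Consequently, for every bounded interval $I$ there is a $c_0\in(0,1]$ such that
\begin{equation}\label{c0}
\eta^3\,\EE\|G^2\delta_0\|^2\ge c_0,\qquad E\in I,\quad0<\eta\le1 .
\end{equation}
\end{enumerate}
\end{lemma}

The proof is given in Section~\ref{sectech}.

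\begin{proof}[Proof of Theorem~\ref{scthm}]
By Lemma~\ref{basic}(iii) and ergodicity, the spectrum almost surely meets every interval with rational endpoints, so it is $\RR$. The first bound in \eqref{dims} excludes an absolutely continuous part and the second excludes atoms. By stationarity it therefore suffices to prove \eqref{dims} for $x=0$.

For almost every $E$ the limit $G(0,0;E+i0)$ is finite and non-zero. At such $E$, the function $\gamma=\rho/|G(0,0)|^2$ has the same exponents as $\rho$. Take $\alpha\in(0,1)$ from Theorem~\ref{mainthm}. By Fubini's theorem, almost surely the set $\Nn$ of $E\in I$ that violate
\begin{equation}\label{gammaexp}
\limsup_{\eta\downarrow0}\frac{\log\gamma(E+i\eta)}{\log\eta}\ge\alpha,\qquad
\liminf_{\eta\downarrow0}\frac{\log\gamma(E+i\eta)}{\log\eta}\le1-\alpha
\end{equation}
is Lebesgue null. This set does not depend on $W(0,0)$. So \eqref{specav} shows that almost surely \eqref{gammaexp} holds at $\mu_0$-almost every $E\in I$. Fix such an $E$.

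By \eqref{schur} we have $\rho\le1/\gamma$, so
\[
\mu_0([E-\eta,E+\eta])\le2\eta\rho(E+i\eta)\le2\eta/\gamma(E+i\eta).
\]
The second bound in \eqref{gammaexp} now gives $d_0^+(E)\ge\alpha$.

Discarding a $\mu_0$-null set, we may assume $\liminf_{r\downarrow0}\mu_0([E-r,E+r])/r>0$. Then $\rho(E+i\eta)$ stays bounded below as $\eta\downarrow0$. Suppose $d_0^-(E)>1-\epsilon$ with $0<\epsilon<\alpha/2$. Then $\mu_0([E-r,E+r])=O(r^{1-\epsilon})$, and summing over dyadic $r$ gives
\[
|G(0,0;E+i\eta)|\le\int\frac{d\mu_0(s)}{|s-E-i\eta|}=O(\eta^{-\epsilon}).
\]
Hence $\gamma=\rho/|G(0,0)|^2$ is at least a constant times $\eta^{2\epsilon}$. This contradicts the first bound in \eqref{gammaexp}, so $d_0^-(E)\le1-\alpha/2$.
\end{proof}

\section{Reduction of Theorem~\ref{mainthm} to the hyperbolic derivative}\label{secred}

The map $z\mapsto G(x,x;z)$ sends the upper half-plane to itself, and its derivative is $\psi_x^T\psi_x=\sum_y\psi_x(y)^2$. Measured in the hyperbolic metric, this derivative has size
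\begin{equation}\label{theta}
\theta_x(z)=\frac{\eta\,|\partial_zG(x,x)|}{\Im G(x,x)}=\frac{|\psi_x^T\psi_x|}{\|\psi_x\|^2}\in[0,1].
\end{equation}
We write $\theta=\theta_0$. By \eqref{schur}, $\theta$ does not depend on $W(0,0)$. Thus \eqref{specav} gives
\begin{equation}\label{unweight}
\EE[\rho\,\theta^2]\le C\,\EE[\theta^2],\qquad\EE[\rho\,(1-\theta^2)]\le C\,\EE[1-\theta^2].
\end{equation}

Let $\EE_\tau$ be the average over a standard Cauchy variable $\tau$. For a bounded harmonic function on the upper half-plane that is continuous up to $\RR$, this average is the value at $i$. If $f$ is bounded and holomorphic there, continuous up to $\RR$, and takes values in a Hilbert space, then
\begin{equation}\label{parseval}
\EE_\tau\|f(\tau)\|^2\ge\|f(i)\|^2+4\|f'(i)\|^2 .
\end{equation}
To see this, substitute $\tau=i(1+\omega)/(1-\omega)$ and use Parseval's identity on the unit circle.

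\begin{lemma}[Logarithmic moment]\label{jensen}
For every realization of $H$,
\begin{align}
\EE_\tau\log\rho\big(E+\tfrac\eta2\tau+i\tfrac\eta2\big)&\le\log\rho(E+i\eta)-\tfrac14\theta(E+i\eta)^2,\label{down}\\
\log\rho(E+i\eta)&\ge\log\rho(E+i)-\int_\eta^1\theta(E+iy)\,\frac{dy}y .\label{up}
\end{align}
\end{lemma}

\begin{proof}
Let $M(\tau)=G(0,0;E+\frac\eta2\tau+i\frac\eta2)$, $M_0=M(i)$ and $f=(M-M_0)/(M-\bar M_0)$. Then $|f|<1$, $f(i)=0$, $|f'(i)|=\theta(E+i\eta)/4$, and
\[
\frac{\Im M}{\Im M_0}=\frac{1-|f|^2}{|1-f|^2}.
\]
As $M$ is bounded, $\log|1-f|$ is a bounded harmonic function, and it vanishes at $i$. Now \eqref{down} follows from $\log(1-|f|^2)\le-|f|^2$ and \eqref{parseval}. Inequality \eqref{up} follows from $|\partial_\eta\log\rho|\le\theta/\eta$.
\end{proof}

Thus a lower bound on $\theta$ forces $\rho$ to decay like a power, and an upper bound below $1$ limits that power. We will obtain both bounds from two lemmas, whose proofs are also in Section~\ref{sectech}.

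The first needs a slightly larger class of operators. Let $f_1,\dots,f_k\in\ell^2(\ZZ)$ be real with $\sum\|f_i\|^2\le J(0)/2$. Splitting the covariance of the diagonal of $W$, we can write
\begin{equation}\label{split}
H=H'-\sum_ig_if_i\qquad\text{in distribution.}
\end{equation}
Here the $f_i$ act as potentials and the $g_i$ are independent standard Gaussians, independent of $H'$. The off-diagonal entries of $H'$ are those of $H$, and those of $W$ remain independent of everything else. The diagonal of $H'$ contains an i.i.d.\ Gaussian summand of variance $J(0)/2$ that is independent of everything else.

We also allow complex potentials $\zeta$ that are bounded and satisfy $\inf Y>0$, where $Y=\Im\zeta$. We call them \emph{admissible}. The resolvent $G=(H'-\zeta)^{-1}$ is again symmetric, and
\begin{equation}\label{ward}
P:=\Im G=G^*YG=GYG^*,\qquad\|Y^{1/2}GY^{1/2}\|\le1 .
\end{equation}
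The norm bound holds because $X=Y^{1/2}GY^{1/2}$ satisfies $X^*X=\Im X$. For finite $B\subset\ZZ$ put $N_B=\tr\chi_BP$.

\begin{lemma}\label{moments}
Let $G=(H-\zeta)^{-1}$ or $G=(H'-\zeta)^{-1}$, with $\zeta$ nonrandom and admissible. If $Y\ge y>0$ on $B$, then $\EE N_B^k\le C(|B|+1/y)^k$ for $k=1,2,3$.
\end{lemma}

For the second lemma, let $\Bb$ be a family of disjoint intervals of $R$ sites each. Let $\partial_{xy}$ be the derivative with respect to $H$ in the direction $e_{xy}=|x\rangle\langle y|+|y\rangle\langle x|$, so that $\partial_{xy}G=-Ge_{xy}G$. For a function $F$ of $H$ with values in a Hilbert space, put
\[
|\nabla F|^2=R^{-2}\sum_{B\in\Bb}\sum_{x,y\in B}\|\partial_{xy}F\|^2,\qquad
|\nabla^2F|^2=R^{-2}\sum_{B\in\Bb}\sum_{x,y\in B}|\nabla\partial_{xy}F|^2 .
\]

\begin{lemma}\label{gauss}
{\rm(i)} Suppose $F$ is bounded, and smooth with bounded first and second derivatives in any finite set of entries of $H$. Then, with $C$ independent of $R$ and $\Bb$,
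\begin{equation}\label{interp}
\EE|\nabla F|^2\le C\big(\EE\|F\|^2\big)^{1/2}\big(\EE|\nabla F|^2+\EE|\nabla^2F|^2\big)^{1/2}.
\end{equation}
{\rm(ii)} For bounded matrices $U,V,V'$ and finite $B$,
\begin{gather}
2\|U\chi_B\|_2^2\|\chi_BV\|_2^2\le\sum_{x,y\in B}\|Ue_{xy}V\|_2^2\le4\|U\chi_B\|_2^2\|\chi_BV\|_2^2,\label{bil1}\\
\sum_{x,y\in B}\|V^Te_{xy}V'+V'^Te_{xy}V\|_2^2\ge4\|\chi_BV\|_2^2\|\chi_BV'\|_2^2 .\label{bil2}
\end{gather}
\end{lemma}

Inequality \eqref{interp} says that a function with a substantial gradient and a controlled Hessian cannot be small. This is where the lower bound in \eqref{J} enters at all scales.

\section{Estimates for the hyperbolic derivative}\label{secest}

In this section $R\ge t$ is an integer and $\Bb$ is the partition of $\ZZ$ into the intervals $[kR,(k+1)R)$. Let $B_0=[0,R)$. For random variables $X_x$ indexed by $x\in\ZZ$ we write $\Av X_x=R^{-1}\sum_{x\in B_0}\EE X_x$. Put
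\[
v_x=\sqrt\eta\,\psi_x,\qquad\nu_B=N_B/R .
\]
Then $\|v_x\|^2=\rho_x$ and $\sum_{x\in\ZZ}\|\chi_Bv_x\|^2=N_B$. Lemma~\ref{moments} and the identity $\|G\chi_B\|_2^2=tN_B$ give
\begin{equation}\label{nu}
\EE\nu_B^k\le C\quad(k\le3),\qquad R^{-2}\|G\chi_B\|_2^2\le\nu_B .
\end{equation}
Suppose $X_B\ge0$ are random variables that are covariant under shifts by $R$. By stationarity we may exchange the roles of $x$ and $B$, which gives
\begin{equation}\label{transport}
\Av\sum_{B\in\Bb}X_B\|\chi_Bv_x\|^2=\EE[X_{B_0}\nu_{B_0}].
\end{equation}

We will apply \eqref{interp} to
\[
F_x^+=\frac{v_x^Tv_x}{\|v_x\|},\qquad F_x^-=v_x-\Theta_x\bar v_x,\qquad\text{where }\Theta_x=\frac{v_x^Tv_x}{\|v_x\|^2}.
\]
These satisfy $|F_x^+|^2=\rho_x\theta_x^2$ and $\|F_x^-\|^2=\rho_x(1-\theta_x^2)$.

\begin{lemma}\label{tiling}
We have $\Av|\nabla F_x^\pm|^2\le C(\EE\|F_0^\pm\|^2)^{1/2}$, with $C$ independent of $z$ and of $R\ge t$.
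\end{lemma}

\begin{proof}
Each $F_x^\pm$ is a function of $v_x\ne0$ whose first derivative is bounded by $C$ and whose second derivative is bounded by $C/\|v_x\|$. Hence
\[
|\nabla F_x^\pm|\le C|\nabla v_x|,\qquad|\nabla^2F_x^\pm|\le C|\nabla^2v_x|+C|\nabla v_x|^2/\|v_x\| .
\]
Let $k_{BB'}=R^{-2}\|\chi_BG\chi_{B'}\|_2^2$. This kernel is symmetric, and $\sum_{B'}k_{BB'}\le\nu_B$. From $\partial_{yy'}v_x=-Ge_{yy'}v_x$, \eqref{bil1}, \eqref{nu} and the Cauchy--Schwarz inequality,
\begin{gather*}
|\nabla v_x|^2\le4\sum_B\nu_B\|\chi_Bv_x\|^2,\qquad
\frac{|\nabla v_x|^4}{\|v_x\|^2}\le16\sum_B\nu_B^2\|\chi_Bv_x\|^2,\\
|\nabla^2v_x|^2\le C\sum_B\Big(\sum_{B'}k_{BB'}\nu_{B'}\Big)\|\chi_Bv_x\|^2 .
\end{gather*}
By \eqref{transport} and \eqref{nu}, the first two have bounded averages. So does the third, because by symmetry of $k$ and stationarity
\[
\EE\sum_{B'}\nu_{B_0}k_{B_0B'}\nu_{B'}\le\tfrac12\EE\sum_{B'}k_{B_0B'}(\nu_{B_0}^2+\nu_{B'}^2)=\EE\,\nu_{B_0}^2\sum_{B'}k_{B_0B'}\le\EE\nu_{B_0}^3 .
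\]
Now apply \eqref{interp} to each $F_x^\pm$ and average over $x\in B_0$. Note that $\EE\|F_x^\pm\|^2$ does not depend on $x$.
\end{proof}

\begin{prop}\label{notone}
For every bounded interval $I$ there is a $c>0$ such that $\EE\,\theta(E+i\eta)\le1-c$ for all $E\in I$ and $0<\eta\le1$.
\end{prop}

\begin{proof}
Take $R=\lceil2t/c_0\rceil$, with $c_0$ from \eqref{c0}. Write $F_x=F_x^-$. Since $\Theta_x\bar v_x=v_x-F_x$ and $G-\bar G=2iP$,
\[
\partial_{yy'}F_x=-2iPe_{yy'}v_x-\bar Ge_{yy'}F_x-(\partial_{yy'}\Theta_x)\,\bar v_x .
\]
Apply the projection $\Pi$ onto the orthogonal complement of $\bar v_x$, which removes the last term. As $1-\Pi$ has rank one and $\|P\|\le t$,
\[
\|\Pi P\chi_B\|_2^2\ge X_B:=\big(\|P\chi_B\|_2^2-t^2\big)_+ .
\]
Thus \eqref{bil1} and \eqref{nu} give
\begin{equation}\label{twostates}
R^{-2}\sum_BX_B\|\chi_Bv_x\|^2\le C|\nabla F_x|^2+C\sum_B\nu_B\|\chi_BF_x\|^2 .
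\end{equation}

We apply $\Av$ to both sides. Since $P\ge\eta P^2$, we have $N_B\ge\eta X_B$. By \eqref{c0},
\[
\EE\|P\chi_B\|_2^2=R\eta^2\,\EE\|G^2\delta_0\|^2\ge c_0Rt\ge2t^2,
\]
so $\EE X_B\ge t^2$. By \eqref{transport}, the left side of \eqref{twostates} therefore has average at least
\[
R^{-3}\eta\,\EE X_{B_0}^2\ge(t/R)^3\ge(c_0/3)^3 .
\]
On the right, Lemma~\ref{tiling} bounds the first term. For the second we use the Cauchy--Schwarz inequality, $\|\chi_BF_x\|\le2\|\chi_Bv_x\|$ and \eqref{transport}:
\[
\Av\sum_B\nu_B\|\chi_BF_x\|^2\le\big(\EE\|F_0\|^2\big)^{1/2}\big(4\,\EE\nu_{B_0}^3\big)^{1/2}.
\]
It follows that $\EE[\rho(1-\theta^2)]=\EE\|F_0\|^2\ge c$. Now use \eqref{unweight} and $1-\theta\ge(1-\theta^2)/2$.
\end{proof}

The opposite bound needs information on where the wave $\psi_0$ lives. Define a measure on $\ZZ$ by
\[
w_z(r)=\eta^2\,\EE\big[|G(0,r)|\,|G^2(0,r)|\big].
\]
By symmetry of $G$ and stationarity it is even. Since $\Im\langle\psi_0,G\psi_0\rangle=\eta\|G^2\delta_0\|^2$, \eqref{c0} shows that $w_z(\ZZ)\ge c_0$ for $E\in I$.

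For $E_0\in\RR$ and $n\ge2$, let $\Jj_n=\{j\in\ZZ:n<j\le3n/2\}$. We average functions of $z$ over energies and scales by
\[
\langle f\rangle_{E_0,n}=\frac1{|\Jj_n|}\sum_{j\in\Jj_n}\frac1{2\eta_n}\int_{|E-E_0|\le\eta_n}f(E+i\eta_j)\,dE .
\]
The key estimate \eqref{key} of the next section says that, in this average, $w_z$ is concentrated on $|r|=O(t)$.

\begin{prop}\label{notzero}
For every bounded interval $I$ there are $c>0$ and $n_0$ such that $\langle\EE\,\theta^2\rangle_{E_0,n}\ge c$ for all $E_0\in I$ and $n\ge n_0$.
\end{prop}

\begin{proof}
Take $c_0$ for the $1$-neighborhood of $I$. By \eqref{key} there are a power of two $K$ and an $n_0$ such that
\begin{equation}\label{inside}
\big\langle w_z(\{|r|\le Kt\})\big\rangle_{E_0,n}\ge c_0/2,\qquad E_0\in I,\quad n\ge n_0 .
\end{equation}
Let $t=2^j$ and $R=4Kt$. We have $\partial_{yy'}(\psi_x^T\psi_x)=-2(G\psi_x)^Te_{yy'}\psi_x$. Keeping only the block $B_0$ in \eqref{bil1},
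\[
|\nabla(\psi_x^T\psi_x)|\ge R^{-1}\|\chi_{B_0}\psi_x\|\,\|\chi_{B_0}G\psi_x\| .
\]
Also $\partial_{yy'}\|\psi_x\|=-\Re\langle G^*\psi_x,e_{yy'}\psi_x\rangle/\|\psi_x\|$, so that
\[
\big|\nabla\|\psi_x\|\big|\le2R^{-1}\|G^*\psi_x\|\le2\|\psi_x\| .
\]
Differentiating the identity $\eta\,\psi_x^T\psi_x=\sqrt\eta\,\|\psi_x\|F_x^+$ we obtain
\[
\eta^2\|\chi_{B_0}\psi_x\|\,\|\chi_{B_0}G\psi_x\|\le4K\sqrt{\rho_x}\,\big(|\nabla F_x^+|+2|F_x^+|\big).
\]
For the $R/2$ sites $x\in[Kt,3Kt)$, the block $B_0$ contains all $y$ with $|y-x|\le Kt$. For these $x$ the expectation of the left side is at least $w_z(\{|r|\le Kt\})$. Average over them and use $\EE\rho\le C$, Lemma~\ref{tiling} and \eqref{unweight}. The result is
\[
w_z(\{|r|\le Kt\})\le CK\big(\EE\,\theta^2\big)^{1/4}.
\]
The claim follows from \eqref{inside} and concavity of the fourth root.
\end{proof}

\section{Proof of the key estimate}\label{seckey}

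\begin{theorem}\label{keythm}
Under Assumptions~\ref{ass}, for all $E_0\in\RR$, $n\ge2$ and $K\in\{1,2,4,\dots\}$,
\begin{equation}\label{key}
\big\langle w_z(\{|r|>Kt\})\big\rangle_{E_0,n}\le C\big(K^{-1/4}+2^{-n/8}\big).
\end{equation}
\end{theorem}

Fix $n$ and put $L=4^n$ and $A=\{-L,\dots,-1\}$. We follow the transmission from $A$ to its complement as the absorption $\eta$ is lowered. It starts at $O(\log L)$, decreases on average and stays non-negative. So it drops by $O(1)$ at a typical scale. We then show that fast waves would cause a large drop.

Let $d(x)=\min(|x|,|x+L|)$ and $\epsilon(x)=(1+d(x))^{-2/3}$, and set
\[
f_1=\delta\epsilon\chi_A,\qquad f_2=\delta\epsilon\chi_{A^c},\qquad f_3=\delta\eta_n\chi_A .
\]
We have $\|\epsilon\|\le C$ and $\eta_n^2L=1$. So we can fix $\delta\in(0,1)$, independent of $n$, such that \eqref{split} applies. For admissible $\zeta$, with $Y=\Im\zeta$ and $G=(H'-\zeta)^{-1}$, define the transmission
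\[
T[\zeta]=\sum_{x\in A}\sum_{y\notin A}Y(x)Y(y)|G(x,y)|^2 .
\]
By \eqref{ward} it is finite.

\begin{lemma}\label{cauchy}
Let $D$ be $A$ or $A^c$, let $\zeta$ be admissible, and let $\phi\ge0$ be bounded and vanish on $D$. Then, with $G$ and $Y$ evaluated at $\zeta+i\phi$,
\[
\EE_\tau T[\zeta+\tau\phi]\le T[\zeta+i\phi]-4\,\|Y^{1/2}\chi_DG\phi G\chi_DY^{1/2}\|_2^2 .
\]
\end{lemma}

\begin{proof}
For $\Im\tau\ge0$, let $G$ and $Y$ correspond to $\zeta+\tau\phi$, and put
\[
S(\tau)=\chi_D+2iY^{1/2}\chi_DG\chi_DY^{1/2}.
\]
On $D$ the function $Y$ does not depend on $\tau$, so $S$ is holomorphic, with $S'=2iY^{1/2}\chi_DG\phi G\chi_DY^{1/2}$. For $u\in D$, \eqref{ward} gives
\[
1-\|S(\tau)\delta_u\|^2=4Y(u)\sum_{y\notin D}Y(y)|G(u,y)|^2\ge0 .
\]
The sum of this over $u\in D$ is $4T[\zeta+\tau\phi]$. Apply \eqref{parseval} to each $S(\tau)\delta_u$ and add the results.
\end{proof}

The next lemma is where the upper bound in \eqref{J} is used at its full strength.

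\begin{lemma}\label{apriori}
For $\zeta^*=E_0+i(\eta_n+f_1+f_2)$ we have $\EE\,T[\zeta^*]\le Cn$.
\end{lemma}

\begin{proof}
Let $u\in A$ and $\psi=G\delta_u$. Take the imaginary part of $\langle\chi_A\psi,(H'-\zeta^*)\psi\rangle=\overline{\psi(u)}$ and use \eqref{ward}. This gives
\[
\sum_{y\notin A}Y(y)|\psi(y)|^2=\sum_{x\in A,\,y\notin A}H'(x,y)\Im\big(\psi(x)\overline{\psi(y)}\big).
\]
Multiply by $Y(u)$ and sum over $u\in A$. With $\Gamma=GY\chi_AG^*$, which satisfies $0\le\Gamma\le P$, we get
\[
T[\zeta^*]=\sum_{x\in A,\,y\notin A}H'(x,y)\Im\Gamma(x,y).
\]
The sum converges absolutely in $L^1$, since $\Gamma$ is bounded and the off-diagonal part of each row of $H'$ has finite expected norm.

The term $-\lambda\Delta$ contributes two bonds. Their expectation is at most $C$, because $|\Gamma(x,y)|^2\le P(x,x)P(y,y)$ and $\EE P(x,x)\le C$ as in \eqref{specav}. For $W$ we use Gaussian integration by parts. From $\partial_{xy}\Gamma=-Ge_{xy}\Gamma-\Gamma e_{xy}G^*$,
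\[
\partial_{xy}\Im\Gamma(x,y)=\Gamma(x,x)P(y,y)-P(x,x)\Gamma(y,y)-2\Re G(x,y)\Im\Gamma(x,y).
\]
Therefore
\begin{equation}\label{ibp}
\EE\,T[\zeta^*]\le C+\sum_{x\in A,\,y\notin A}J(x-y)\,\EE\big[P(x,x)P(y,y)+2|G(x,y)||\Gamma(x,y)|\big].
\end{equation}

For $k\ge0$ let $V_k=\{x:d(x)\le2^k\}$, $A_k=A\cap V_k$ and $l_k=\min(2^k,L)$. A pair in \eqref{ibp} with $2^{k-1}<|x-y|\le2^k$ lies in $A_k\times V_k$ and has $J(x-y)\le C4^{-k}$. We have $|V_k|\le C2^k$ and $1/Y\le C2^k$ on $V_k$. Likewise $|A_k|\le Cl_k$ and $1/Y\le Cl_k$ on $A_k$. By \eqref{ward},
\[
\|\chi_{A_k}G\chi_{V_k}\|_2^2\le C2^kN_{A_k},\qquad\|\chi_{A_k}\Gamma\chi_{V_k}\|_2^2\le N_{A_k}N_{V_k}.
\]
By Lemma~\ref{moments}, these pairs thus contribute at most
\[
C4^{-k}\,\EE\big[N_{A_k}N_{V_k}+N_{A_k}(2^kN_{V_k})^{1/2}\big]\le C2^{-k}l_k .
\]
The sum over $k$ is at most $C\log L$.
\end{proof}

We now return to $G=(H-z)^{-1}$ and put
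\begin{gather*}
T(z)=\eta^2\|\chi_AG\chi_{A^c}\|_2^2,\qquad F_D=\eta^2\chi_DG\chi_{D^c}G\chi_D,\\
\Gg(z)=\EE\big[\|F_A\|_2^2+\|F_{A^c}\|_2^2\big].
\end{gather*}

\begin{lemma}[Sum rule]\label{sumrule}
We have $\langle\Gg\rangle_{E_0,n}\le C$ and $\langle\EE\,T\rangle_{E_0,n}\le Cn$.
\end{lemma}

\begin{proof}
Let $\tau_1,\tau_2$ and $\sigma_j,\sigma_j'$ ($j\ge n$) be independent standard Cauchy variables, independent of $H'$. Define
\begin{align*}
\zeta_n&=E_0+i\eta_n+\tau_1f_1+\tau_2f_2,\\
\zeta_{j+1}&=\zeta_j+\eta_{j+1}\big((\sigma_j-i)\chi_A+(\sigma_j'-i)\chi_{A^c}\big).
\end{align*}
Then $\Im\zeta_j=\eta_j$. Let $F_D[\zeta_j]$ be $F_D$ formed with $\eta_j$ and $(H'-\zeta_j)^{-1}$.

Lemma~\ref{cauchy} with $\phi=f_1$ and then $\phi=f_2$, together with Lemma~\ref{apriori}, gives $\EE\,T[\zeta_n]\le Cn$. Next use Lemma~\ref{cauchy} with $\phi=\eta_{j+1}\chi_{D^c}$, and once more with the roles of $D$ and $D^c$ exchanged, dropping the second gain. For either choice of $D$ this gives
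\[
\EE\,T[\zeta_{j+1}]\le\EE\,T[\zeta_j]-\EE\|F_D[\zeta_j]\|_2^2 .
\]
Since $T\ge0$, it follows that
\begin{equation}\label{telescope}
\sup_{j\ge n}\EE\,T[\zeta_j]\le Cn,\qquad\sum_{j\ge n}\EE\|F_D[\zeta_j]\|_2^2\le Cn .
\end{equation}

It remains to replace the Cauchy variables by Gaussian ones. Let $j>n$ and $\ell=\eta_n-\eta_j\in[\eta_n/2,\eta_n]$. By stability of the Cauchy law,
\[
\zeta_j=E+i\eta_j+\tau_1f_1+\tau_2f_2+\tau_3f_3,\qquad E=E_0+\ell\sigma',\qquad\tau_3=\frac{\ell(\sigma-\sigma')}{\delta\eta_n},
\]
where $\tau_1,\tau_2,\sigma,\sigma'$ are independent standard Cauchy variables. On the set $|E-E_0|\le\eta_n$, the joint density of $(E,\tau_1,\tau_2,\tau_3)$ is at least
\[
\frac c{\eta_n}\prod_{i=1}^3\frac1{1+\tau_i^2}\ge\frac{c'}{\eta_n}\prod_{i=1}^3e^{-\tau_i^2/2}.
\]
By \eqref{split}, every non-negative function $X$ of the pair $(H'-\zeta_j,\eta_j)$ therefore satisfies
\[
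\frac1{2\eta_n}\int_{|E-E_0|\le\eta_n}\EE\,X(H-E-i\eta_j,\eta_j)\,dE\le C\,\EE\,X(H'-\zeta_j,\eta_j).
\]
Apply this to the quantities in \eqref{telescope} and use $|\Jj_n|\ge n/3$.
\end{proof}

\begin{lemma}\label{shell}
If $t$ and $K$ are positive integers with $Kt\le L$, then
\[
w_z(\{Kt/2<|r|\le Kt\})\le C\big(\Gg(z)/K\big)^{1/4}.
\]
\end{lemma}

\begin{proof}
For $D=A$ consider the window $[0,Kt)$, and for $D=A^c$ the window $[-Kt,0)$. In either case, let $\Bb$ be the partition of the window into $K$ intervals of $R=t$ sites. Put
\[
\Psi=\eta^{1/2}G\chi_D,\qquad\Phi=\eta^{3/2}G\chi_{D^c}G\chi_D,\qquad\nu_B=N_B/t .
\]
Then $\|\chi_B\Psi\|_2^2\le N_B$, $\|\chi_B\Phi\|_2^2\le N_B$, and
\[
\partial_{xy}F_D=-\Psi^Te_{xy}\Phi-\Phi^Te_{xy}\Psi .
\]
By \eqref{bil1} and \eqref{bil2},
\begin{equation}\label{gradF}
4\eta^2\sum_B\|\chi_B\Psi\|_2^2\|\chi_B\Phi\|_2^2\le|\nabla F_D|^2\le C\sum_B\nu_B^2 .
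\end{equation}

A second derivative of $F_D$ is a sum of six terms $V^Te_{xy}Ue_{x'y'}V'$. Here $V,V'\in\{\Psi,\Phi\}$, and $U$ is $G$ or $\eta G\chi_{D^c}G$. For both choices of $U$ the kernel $k_{BB'}=\eta^2\|\chi_BU\chi_{B'}\|_2^2$ is symmetric with $\sum_{B'}k_{BB'}\le\nu_B$. So
\[
\sum_{B,B'}\nu_Bk_{BB'}\nu_{B'}\le\sum_B\nu_B^3,\qquad\text{and hence}\qquad|\nabla^2F_D|^2\le C\sum_B\nu_B^3 .
\]
By Lemma~\ref{moments} and \eqref{interp}, $\EE|\nabla F_D|^2\le C(K\Gg)^{1/2}$. With \eqref{gradF} and the Cauchy--Schwarz inequality this yields
\begin{equation}\label{window}
\eta\,\EE\sum_B\|\chi_B\Psi\|_2\|\chi_B\Phi\|_2\le CK^{3/4}\Gg^{1/4}.
\end{equation}

Now consider
\[
\Omega=\eta^3\,\EE\sum_{0\le x<Kt}\ \sum_{-Kt\le y<0}|G(x,y)|\,|G^2(x,y)|,
\]
and insert $G^2(x,y)=(G\chi_{A^c}G)(x,y)+(G\chi_AG)(y,x)$. For the first part, apply the Cauchy--Schwarz inequality with $x$ in a block and $y\in A$. This bounds it by the left side of \eqref{window} for $D=A$. In the same way the second part is bounded by the left side of \eqref{window} for $D=A^c$. Hence $\Omega\le CK^{3/4}\Gg^{1/4}$.

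On the other hand, each difference $r=x-y$ with $1\le r\le Kt$ occurs $r$ times in $\Omega$. So $\Omega\ge\frac K2\,w_z(\{Kt/2<r\le Kt\})$. As $w_z$ is even, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{keythm}]
Let $t=2^j$ with $j\in\Jj_n$, so that $t/L\le2^{-n/2}$. Summing Lemma~\ref{shell} over the values $2K,4K,\dots,L/t$ gives
\[
w_z(\{Kt<|r|\le L\})\le CK^{-1/4}\Gg(z)^{1/4}.
\]
If $x\in A$ and $|y-x|>L$, then $y\notin A$. Hence $\EE\,T(z)\ge L\eta^2\,\EE\sum_{|r|>L}|G(0,r)|^2$. Also $\eta^3\EE\|G^2\delta_0\|^2\le\EE\rho\le C$. By the Cauchy--Schwarz inequality,
\[
w_z(\{|r|>L\})\le C\big(t\,\EE\,T(z)/L\big)^{1/2}.
\]
Average both bounds, using concavity and Lemma~\ref{sumrule}. The result is at most $CK^{-1/4}+C(n2^{-n/2})^{1/2}$, which implies \eqref{key}.
\end{proof}

\section{Proof of Theorem~\ref{mainthm} and Corollary~\ref{cor}}\label{secmain}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
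By Lemma~\ref{basic}(ii) it suffices to bound $\EE\beta_\pm(E)$. Put $X(E,\eta)=\log\rho(E+i\eta)/\log\eta$. We have $\rho\le1/\eta$, and $\rho\ge\eta/\|(H-z)\delta_0\|^2$ by Jensen's inequality. So for $\eta\le1/2$,
\begin{equation}\label{dominate}
-1\le X(E,\eta)\le1+\frac{2\log(1+|E|+\|H\delta_0\|)}{\log(1/\eta)} .
\end{equation}
In particular $|\beta_\pm|\le1$.

By \eqref{up} and Proposition~\ref{notone}, $\limsup_{\eta\downarrow0}\EE X(E,\eta)\le1-c$ for $E\in I$. Fatou's lemma gives $\EE\beta_-(E)\le1-c$.

For $\beta_+$, fix $E_*\in I$ and $k\ge0$. Let $E_k=E_*$ and $E_{j+1}=E_j+\eta_{j+1}\tau_j$, where the $\tau_j$ are independent standard Cauchy variables, independent of $H$. Iterating \eqref{down} gives, for $m>k$,
\begin{equation}\label{iterate}
\EE\log\rho(E_m+i\eta_m)\le\EE\log\rho(E_*+i\eta_k)-\frac14\sum_{j=k}^{m-1}\EE\,\theta(E_j+i\eta_j)^2 .
\end{equation}
For $j>k$, the variable $E_j$ is Cauchy distributed with center $E_*$ and width $\eta_k-\eta_j\in[\eta_k/2,\eta_k]$. Its density is at least $c/\eta_k$ on $[E_*-\eta_k,E_*+\eta_k]$. For $n>k$, divide this interval into $2^{n-k}$ intervals of length $2\eta_n$. Apply Proposition~\ref{notzero}, for the $1$-neighborhood of $I$, to each of them. For large $n$ we obtain
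\[
\sum_{j\in\Jj_n}\EE\,\theta(E_j+i\eta_j)^2\ge cn,
\]
with $c$ independent of $k$ and $E_*$. Taking $m=2n$ in \eqref{iterate},
\[
\liminf_{n\to\infty}\EE X(E_{2n},\eta_{2n})\ge c'>0 .
\]

The density of $E_{2n}$ converges to the Poisson kernel of the point $E_*+i\eta_k$ and is at most twice that kernel. By \eqref{dominate} the reverse Fatou lemma applies, and
\[
\frac1\pi\int\frac{\eta_k}{(E-E_*)^2+\eta_k^2}\,\EE\beta_+(E)\,dE\ge c' .
\]
Let $k\to\infty$. The Poisson integral of a bounded function converges to it almost everywhere, so $\EE\beta_+(E_*)\ge c'$ for almost every $E_*\in I$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For $g=0$ this is the theorem of Kunz and Souillard \cite{KS}, for which \cite{FLSSS} gives another proof. For $g\ne0$ the matrix $gW$ satisfies \eqref{J} with a different $\kappa$, and Theorem~\ref{scthm} applies.
\end{proof}

\section{Proof of Lemmas~\ref{basic}, \ref{moments} and \ref{gauss}}\label{sectech}

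\begin{proof}[Proof of Lemma~\ref{basic}]
(i) The operator $-\lambda\Delta+Q$ is bounded, so it is enough to treat $W$. Its rows are almost surely in $\ell^2$. Let $f_m(x)=(1-|x|/m)_+$. By \eqref{J},
\[
\EE\|[f_m,W]\|_2^2\le2\sum_{|x|\le m}\sum_rJ(r)\min(1,r^2/m^2)\le C .
\]
By Fatou's lemma, almost surely some subsequence of $[f_m,W]$ is bounded. Its entries tend to zero, so it tends to zero weakly. If $\phi\in\ell^2$ and $W^*\phi=\pm i\phi$, then along this subsequence
\[
\pm\langle\phi,f_m\phi\rangle=\Im\langle f_m\phi,W^*\phi\rangle=\tfrac1{2i}\langle\phi,[f_m,W]\phi\rangle\to0 .
\]
Thus $\phi=0$. Deleting finitely many rows and columns is a bounded perturbation, so the restrictions of $H$ used in this paper are self-adjoint as well.

(ii) Since $|\partial_\eta\log\rho_x|\le1/\eta$, the exponents may be computed along $\eta_j$. Let $M$ be the $2\times2$ block of $H$ on $\{0,1\}$. The corresponding block of $G$ is $(M-\Xi(z))^{-1}$. Here $\Xi$ is symmetric, does not depend on $W(0,0)$, $W(0,1)$, $W(1,1)$, and has real positive definite imaginary part $\Gamma$. Therefore
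\[
\rho_0=\frac{\|\Gamma^{1/2}u\|^2}{|\det(M-\Xi)|^2},\qquad u=(M_{11}-\Xi_{11},\ \Xi_{01}-M_{01}).
\]
The entries of $\Xi-z$ are Borel transforms of finite measures. So for almost every $E$, almost surely, $\Xi(E+i0)$ exists and is finite. Then $\det(M-\Xi(E+i0))\ne0$ almost surely, since it is a non-zero polynomial in three Gaussian variables. This gives $\rho_0=O(\|\Gamma\|)$ as $\eta\downarrow0$.

Let $\omega$ be a real unit eigenvector of $\Gamma$ for its largest eigenvalue. Then $\|\Gamma^{1/2}u\|\ge\|\Gamma\|^{1/2}|\omega\cdot\Re u|$. Conditionally on $Q$ and the other entries of $W$, the number $\omega\cdot\Re u$ is Gaussian with variance at least $c$. By the Borel--Cantelli lemma, almost surely $|\omega\cdot\Re u|\ge j^{-2}$ at $z=E+i\eta_j$ for all large $j$. Thus
\[
\log\rho_0(E+i\eta_j)=\log\|\Gamma(E+i\eta_j)\|+O(\log j).
\]
The same holds for $\rho_1$, so $\rho_0$ and $\rho_1$ have the same exponents. Hence $\beta_\pm(E)$ are almost surely shift invariant. The shift acts on $(Q,W)$ as the product of an ergodic and a Bernoulli system, so it is ergodic, and (ii) follows.

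(iii) Use \eqref{split} with the single function $f(x)=\delta(1+|x|)^{-2/3}$, for a small $\delta>0$. For $\Im\tau\ge0$ let
\[
\phi(\tau)=\langle h,(H'^\circ-z-\tau f)^{-1}h\rangle,
\]
where $H'^\circ$ is the restriction of $H'$ to $\ZZ\setminus\{0\}$. At a standard Gaussian $\tau$ this has the law of $\Sigma-z$. The function $\phi$ is bounded and holomorphic with positive imaginary part. So $|\phi|^{1/2}\le\sqrt2\,\Re(\phi/i)^{1/2}$, and the right side is harmonic. By \eqref{ward},
\[
\EE_\tau|\phi(\tau)|^{1/2}\le\sqrt2\,|\phi(i)|^{1/2}\le\sqrt2\,\|f^{-1/2}h\| .
\]
By \eqref{J}, $\EE\|f^{-1/2}h\|^2\le C$. The Gaussian density is at most a constant times the Cauchy density, so $\EE|\Sigma-z|^{1/2}\le C$.

Hence, for $E$ in a bounded interval and $\eta\le1$, there is a constant $C_1$ such that $|\Sigma-Q(0)|\le C_1$ with probability at least $1/2$. On this event, \eqref{schur} shows that $\EE_0\rho$ is $\pi$ times the integral of the Gaussian density against a Cauchy law whose center and width are at most $C_1$ in modulus. This is at least $c$. So $\EE\rho\ge c$, and letting $\eta\downarrow0$ gives the lower bound on the density of $\EE\mu_0$. Finally, \eqref{c0} follows from
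\[
\eta^3\,\EE\|G^2\delta_0\|^2=\int\frac{\eta^3\,d\EE\mu_0(s)}{((s-E)^2+\eta^2)^2}\ge\frac{\EE\mu_0([E-\eta,E+\eta])}{4\eta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{moments}]
Fix $x\in B$, and let $g_x$ be the independent Gaussian summand of the diagonal at $x$. As in \eqref{specav}, the average of $P(x,x)$ over $g_x$ is at most $C$. Let $\widetilde G$ and $\widetilde N_B$ be formed with $g_x$ replaced by an independent copy. The difference $\chi_B(G-\widetilde G)\chi_B$ has rank at most one, and by \eqref{ward} its norm is at most $2/y$. So $N_B\le\widetilde N_B+2/y$. Since $\widetilde N_B$ is independent of $g_x$ and has the law of $N_B$,
\[
\EE[P(x,x)N_B^k]\le C\,\EE(N_B+2/y)^k,\qquad k\ge0 .
\]
Summing over $x\in B$ gives $\EE N_B^{k+1}\le C|B|\,\EE(N_B+2/y)^k$, and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{gauss}]
(i) By monotone convergence we may assume that $\Bb$ is finite. For $|r|<R$ we have $J(r)\ge\kappa^{-1}R^{-2}$. So, in distribution,
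\[
H=\widetilde H+\frac1{2\sqrt\kappa\,R}\sum_{B\in\Bb}\sum_{x,y\in B}g_{xy}e_{xy},
\]
where the $g_{xy}$ are independent standard Gaussians indexed by ordered pairs and independent of $\widetilde H$.

Condition on $\widetilde H$ and expand $F$ in Hermite polynomials of $g$. Let $a_k$ be the squared $L^2$ norm of the component of degree $k$. The squared $L^2$ norms of $F$, of its gradient in $g$ and of its Hessian in $g$ are $\sum a_k$, $\sum ka_k$ and $\sum k(k-1)a_k$. The last two are the conditional expectations of $(4\kappa)^{-1}|\nabla F|^2$ and $(4\kappa)^{-2}|\nabla^2F|^2$. Now use
\[
\sum ka_k\le\Big(\sum a_k\Big)^{1/2}\Big(\sum k^2a_k\Big)^{1/2},
\]
average over $\widetilde H$, and apply the Cauchy--Schwarz inequality once more.

(ii) For matrices $V,V'$ consider the tensor $Z(x,a;y,b)=V(x,a)V'(y,b)$ with $x,y\in B$. Its norm is $\|\chi_BV\|_2\|\chi_BV'\|_2$. Let $s_1$ exchange $x$ and $y$, and let $s_2$ exchange $a$ and $b$. With $V,V'$ replaced by $\chi_BV,\chi_BV'$, we have
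\begin{gather*}
\langle Z,s_1Z\rangle=\tr(VV^*V'V'^*),\qquad\langle Z,s_2Z\rangle=\tr(V^*VV'^*V'),\\
\langle Z,s_1s_2Z\rangle=|\tr V^*V'|^2 .
\end{gather*}
All three are non-negative. The sum in \eqref{bil2} equals
\[
\|(1+s_1)(1+s_2)Z\|^2=4\langle Z,(1+s_1+s_2+s_1s_2)Z\rangle\ge4\|Z\|^2 .
\]
The sum in \eqref{bil1} equals $\|(1+s_1)Z\|^2$ for the tensor built from $U^T$ and $V$. It therefore lies between $2\|Z\|^2$ and $4\|Z\|^2$.
\end{proof}

\end{document}
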